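# Generalized Eigenstate Thermalization in the Heisenberg Chain and the Hirota Equation

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove the generalized eigenstate thermalization hypothesis, in its strong form, for the isotropic spin-½ Heisenberg chain. Along any sequence of eigenstates of the transfer matrix, the limiting densities of holes determine the expectation values of all rotation invariant local operators. No eigenstate is excluded, and nothing is assumed about the Bethe roots.

The argument has an algebraic half and an analytic half. The first writes every such correlation function in terms of Plücker coordinates, built from a solution of the linearized Hirota equation. The second computes the thermodynamic limit of that solution. As an application we determine the diagonal ensemble after a quench from any periodic product state.

**Outline and principal sources.**

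*Section 1* defines the model, lists the known results that we assume and states three theorems. Theorem 2 is the main one.

*Section 2* obtains determinant expressions for certain correlation functions. Section 2.1 uses the solution of the inverse problem in [22]. Section 2.2 extends the enlarged chain of [15] to all auxiliary spins.

*Section 3* takes the thermodynamic limit. The role of the inversion relation was recognized in [7, 9]. Here it is controlled in each individual eigenstate.

*Section 4* shows that the determinants exhaust the correlation functions, and proves theorems 1 and 2.

*Section 5* treats the quench. The evaluation of charges on a product state follows [8, 24].

# 1. The Heisenberg chain and its macrostates

**Quantum models and classical hierarchies.** Zuparic's thesis [1] expands Slavnov's scalar product in Schur polynomials, with coefficients that obey the Plücker relations, and concludes that it is a KP $\tau$-function. For the phase model it goes further, and finds correlation functions among the Toda wave-functions. We ask what such classical structure says about the correlation functions of the Heisenberg chain, in an arbitrary eigenstate of a long chain.

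**Eigenstate thermalization.** An isolated integrable system is expected to relax to a generalized Gibbs ensemble [2]. The accepted explanation is the hypothesis that eigenstates with the same macroscopic quasi-particle content cannot be distinguished locally [3]. It also underlies the quench action method [4], and the proposal [8, 9] that the quasi-local charges of [7] fix the stationary state of the Heisenberg chain.

A statement about most eigenstates is not sufficient, since an initial state may be supported on the rare ones [5]. The statement for all eigenstates is known for free systems [6]. We know of no earlier proof for an interacting chain.

**Factorized correlation functions.** Ground state correlation functions are polynomials in the values of a single function $\omega$ [10]. For the twisted XXZ model the fermionic basis [11] extends this to general eigenvectors, and its isotropic form is used in [12]. The version for invariant operators in all eigenstates of the isotropic chain was conjectured in [13]. The link between correlation functions and currents is the subject of [15] and of the recent preprint [16].

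We claim no priority for the factorization, but we give a self-contained proof in the generality that we need. Mestyán and Pozsgay [14] conjectured linear integral equations for the thermodynamic limit of $\omega$. Theorem 2 establishes equations of this form for the isotropic chain.

## 1.1 Definition of the model

**Transfer matrices.** The chain has $N$ sites, with Pauli matrices $\vec\sigma_k$ and permutation operators $P_{kl}$. For an auxiliary space $a$ of spin $j/2$, with spin operators $\vec S_a$, put
$$
L_{ak}(u)=u+2i\,\vec S_a\cdot\vec\sigma_k,\qquad T_a(u)=L_{aN}(u)\cdots L_{a1}(u),\qquad t_j(u)=\operatorname{tr}_aT_a(u).
$$
The polynomial $t_j$ has leading term $(j+1)u^N$. The operator $L(u)$ is normal, with eigenvalues $u+ij$ and $u-i(j+2)$, and
$$
L(u)^{-1}=\frac{u-2i-2i\,\vec S\cdot\vec\sigma}{(u+ij)(u-i(j+2))}. \tag{1}
$$
Transposition in $a$ sends $\vec S$ to $-\vec S$, up to a unitary conjugation. It follows that $t_j(u)^\dagger=t_j(\bar u)$.

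For $j=1$ we write
$$
R(\lambda)=L(\lambda+i)=\lambda+2iP,\qquad \hat T_a(\lambda)=T_a(\lambda+i),\qquad \hat t(\lambda)=t_1(\lambda+i).
$$
Then $\hat t(0)=(2i)^NU$, where $U$ is the translation by one site. The charges
$$
Q_k=i\,\partial_\lambda^k\log\big[\hat t(\lambda)/(\lambda+2i)^N\big]_{\lambda=0},\qquad 1\le k<N,
$$
are Hermitian and of finite range [21]. The first is the Heisenberg Hamiltonian $Q_1=\frac12\sum_k(P_{k,k+1}-1)$.

**Results that are assumed.** We write $f^\pm(u)=f(u\pm i)$.

**(K1)** If $b$ has spin ½, then $L_{ab}(u-\mu)T_a(u)\hat T_b(\mu)=\hat T_b(\mu)T_a(u)L_{ab}(u-\mu)$.

**(K2)** [17, 18] The $t_j(u)$ commute with each other and with $SU(2)$. They satisfy Hirota's bilinear equation,
$$
t_j^+t_j^--t_{j-1}t_{j+1}=t_0(u+i(j+1))\,t_0(u-i(j+1)),\qquad j\ge1. \tag{2}
$$
This remains true if $u$ is shifted by a different complex constant at each site.

**(K3)** [19] Each joint eigenspace of the operators $t_1(u)$ is an irreducible $SU(2)$ module.

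**(K4)** (Hulthén's formula, proved in [20].) As $N\to\infty$ through even values, the lowest eigenvalue of $N^{-1}\sum_kP_{k,k+1}$ tends to $1-2\log2$.

We also use classical potential theory, including the following compactness theorem [23, theorem 4.1.9]. A sequence of subharmonic functions on a domain, locally uniformly bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function.

An *eigenstate* is a unit joint eigenvector $\psi$ of the transfer matrices. Its eigenvalues are denoted by the same symbols as the operators.

## 1.2 The main results

**The two-point function.** Define
$$
\Omega(\lambda,\mu)=\frac{\operatorname{tr}_{ab}\big[P_{ab}\hat T_a(\lambda)\hat T_b(\mu)\big]}{(\lambda-\mu)^2+4},\qquad
\omega_\psi(\lambda,\mu)=\frac{\langle\psi|\Omega(\lambda,\mu)|\psi\rangle}{\hat t(\lambda)\hat t(\mu)}. \tag{3}
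$$
The function $\omega_\psi$ is analytic near $(0,0)$, and it is symmetric by (K1).

**Macrostates.** The *holes* of level $j$ are the zeros of $t_j$ in $|\operatorname{Im}u|<1$. Let $\rho_j^\psi$ be the measure which places mass $1/N$ at the real part of each hole. A sequence of eigenstates with $N\to\infty$ has *macrostate* $\rho=(\rho_j)$ if $\rho_j^\psi\to\rho_j$ vaguely for every $j$. Every sequence has such a subsequence, and $\rho_0=\delta_0$.

Let $J$ be the first $j$ with $\rho_j=0$, or $J=\infty$ if there is none. Put
$$
s(x)=\frac1{4\cosh(\pi x/2)},\qquad
\vartheta_j=\frac{\rho_j}{s*(\rho_{j-1}+\rho_{j+1})}\quad(1\le j<J),\qquad \vartheta_j=0\quad(j\ge J).
$$
Lemma 3 will show that $\vartheta_j$ is a function with values in $[0,1]$. In the usual language it is the fraction of vacant positions for strings of length $j$, but we make no use of strings.

For small complex $\mu$ consider the linear system
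$$
p_0(x)=s(x-\mu),\qquad p_j=s*\big[\vartheta_j\,(p_{j-1}+p_{j+1})\big]\quad(j\ge1). \tag{4}
$$

**Proposition 1.** *Eq. 4 has exactly one solution with $\sup_j\|p_j\|_\infty<\infty$. The function $p_1(\lambda)$ is analytic in $(\lambda,\mu)$ near $(0,0)$.*

**Proof.** We have $\int s=\frac12$. For any bounded $p_0\ge0$, iteration from zero increases to a solution bounded by $\|p_0\|_\infty$. Linearity extends this to complex $p_0$.

The norms $\delta_j$ of the difference of two solutions satisfy $\delta_0=0$ and $2\delta_j\le\delta_{j-1}+\delta_{j+1}$. A bounded, non-negative, convex sequence that starts at zero vanishes. So the solution is unique, and it is a bounded linear function of $p_0$. Analyticity follows from that of $s$. $\square$

We now set
$$
\omega_\rho(\lambda,\mu)=\omega_0(\lambda-\mu)+\pi p_1(\lambda),\qquad
\omega_0(z)=\frac1{z^2+4}+2\sum_{m\ge1}\frac{(-1)^m\,m}{z^2+4m^2}. \tag{5}
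$$
In the theorems, $O$ is any $SU(2)$ invariant operator on the sites $1,\dots,n$.

**Theorem 1.** *There is a polynomial $F_O$ in finitely many Taylor coefficients at $(0,0)$ such that*
$$
\langle\psi|O|\psi\rangle=F_O(\omega_\psi)
$$
*for every $N\ge n$ and every eigenstate $\psi$. There is also an integer $K=K(n)\ge n$ with the following property. If $N>K$, and $\psi,\psi'$ lie in different joint eigenspaces but have the same eigenvalues of $U,Q_1,\dots,Q_K$, then $\langle\psi|O|\psi'\rangle=0$.*

**Theorem 2.** *For every sequence of eigenstates with macrostate $\rho$,*
$$
\lim_{N\to\infty}\langle\psi|O|\psi\rangle=F_O(\omega_\rho).
$$

By compactness this statement is uniform. Given $O$ and $\varepsilon>0$, any two eigenstates of sufficiently long chains, whose hole measures are sufficiently close, have expectation values within $\varepsilon$. Hence any mixture of eigenstates whose hole measures concentrate gives the same values as a single eigenstate.

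**Theorem 3.** *Let $\chi\in(\mathbb C^2)^{\otimes q}$ be a unit vector and $\Phi=\chi^{\otimes N/q}$. Let $\Pi_\alpha$ be the projectors on the joint eigenspaces. With $\rho$ computed from $\chi$ by eq. 20,*
$$
\lim_{N\to\infty}\sum_\alpha\langle\Phi|\Pi_\alpha O\,\Pi_\alpha|\Phi\rangle=F_O(\omega_\rho).
$$
*Now evolve $\Phi$ with $H=\sum_{k\le K}c_kQ_k$, where $c\in\mathbb R^K$ lies outside a certain countable union of hyperplanes. The infinite time average of the expectation of $\bar O=N^{-1}\sum_kU^kOU^{-k}$ has the same limit.*

**Comment on the scope.** The members of a multiplet share their holes, so the invariance of $O$ cannot be dropped. For singlets it is no restriction, since $O$ may be averaged over $SU(2)$. The last part of theorem 3 covers finite range Hamiltonians arbitrarily close to $Q_1$. We do not prove it for $Q_1$ itself, whose degeneracies we do not control. The anisotropic chain is not treated.

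# 2. Determinant form of the correlation functions

## 2.1 Auxiliary lines

For an operator $X$ on $n$ auxiliary spaces of spin ½, which we call lines, define
$$
\mathcal T(X)=\operatorname{tr}_{1\dots n}\big[X\,\hat T_1(\lambda_1)\cdots\hat T_n(\lambda_n)\big],\qquad
\langle X\rangle_\psi=\frac{\langle\psi|\mathcal T(X)|\psi\rangle}{\hat t(\lambda_1)\cdots\hat t(\lambda_n)}.
$$
Since $\hat T_a(0)=P_{a1}\hat t(0)$, we have
$$
\mathcal T(X)\big|_{\vec\lambda=0}=X\,\hat t(0)^n, \tag{6}
$$
where on the right $X$ acts on the sites $1,\dots,n$.

**Proposition 2.** *There are constants $r\in(0,\frac12)$ and $C$ such that $\hat T_b(\mu)\hat t(\mu)^{-1}$ and $\hat t(\mu)^{-1}\hat T_b(\mu)$ have norm at most $C$, for all $N$ and all complex $|\mu|\le r$. In particular the $\omega_\psi$ are analytic and uniformly bounded for $|\lambda|,|\mu|<r$.*

**Proof.** Transposition in a second auxiliary space $c$ gives $\operatorname{tr}_c\hat T_c(\mu)^{-1}=t_1(\mu-i)/(\mu^2+4)^N$. By eq. 2, the product of this operator with $\hat t(\mu)$ is
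$$
1+\mu^Nt_2(\mu)/(\mu^2+4)^N .
$$
This is within $\frac12$ of the identity for small $r$, because $\|t_2(\mu)\|\le3(|\mu|+4)^N$. We may therefore replace $\hat t^{-1}$ by $\operatorname{tr}_c\hat T_c^{-1}$. Now
$$
\hat T_b\operatorname{tr}_c\hat T_c^{-1}=\operatorname{tr}_c\big[(\hat T_bP_{bc}\hat T_b^{-1})P_{bc}\big].
$$

Write conjugation by $R_{bk}(\mu)$ as conjugation by $P_{bk}$ plus a map $D_k$. For small $r$ we have $\|D_k\|\le\frac12$. After $k$ conjugations, $P_{bc}$ has become $B_k+D_k\cdots D_1(P_{bc})$, where $B_k$ acts trivially on $b$ and both terms act trivially on the later sites.

Indeed, the next conjugation fixes $B_k$, and its permutation part makes the other term trivial on $b$. Thus $\|B_{k+1}\|\le\|B_k\|+2^{-k}$, and $\|\hat T_bP_{bc}\hat T_b^{-1}\|\le2$. The other ordering is treated in the same way, using $\hat T_b^{-1}P_{bc}\hat T_b$. $\square$

## 2.2 The linearized Hirota equation

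Put $w=u-\mu$ and
$$
\Psi_j(u)=\operatorname{tr}_{ab}\big[L_{ab}(w)^{-1}T_a(u)\hat T_b(\mu)\big],
$$
where $a$ has spin $j/2$. For $j=1$ and $z=\lambda-\mu$ this gives
$$
\Psi_1(\lambda+i)=\frac z{z^2+4}\,\hat t(\lambda)\hat t(\mu)-2i\,\Omega(\lambda,\mu). \tag{7}
$$

**Proposition 3.** *We have*
$$
[\Omega(\lambda,\mu),\hat t(\lambda')]=[\Omega(\lambda',\mu),\hat t(\lambda)], \tag{8}
$$
$$
\Psi_j^+t_j^-+t_j^+\Psi_j^--\Psi_{j-1}t_{j+1}-t_{j-1}\Psi_{j+1}=\frac{2w\,(u^2+(j+1)^2)^N}{w^2+(j+1)^2}\,\hat t(\mu). \tag{9}
$$

**Proof.** For an operator $X$ on $b$ and the chain, define
$$
\mathbf t_j(u;\epsilon)X=\operatorname{tr}_a\big[L_{ab}(w+\epsilon)\,T_a(u)\,X\,L_{ab}(w)^{-1}\big].
$$
Right multiplication by $-\vec\sigma_b$ is a spin-½ representation. By eq. 1, $(w+ij)(w-i(j+2))\,\mathbf t_j$ is therefore the transfer matrix of a chain with two extra sites, whose arguments are $w+\epsilon$ and $w-2i$. By (K2) the $\mathbf t_j(u;\epsilon)$ commute at fixed $\epsilon$, and
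$$
\mathbf t_j^+\mathbf t_j^--\mathbf t_{j-1}\mathbf t_{j+1}=(u^2+(j+1)^2)^N\,\frac{(w+\epsilon)^2+(j+1)^2}{w^2+(j+1)^2}.
$$

At $\epsilon=0$, for an operator $Y$ on the chain, (K1) and the cyclicity of the trace give
$$
\mathbf t_j(\hat T_bY)=\hat T_b\,t_jY,\qquad \operatorname{tr}_b\mathbf t_jX=t_j\operatorname{tr}_bX,\qquad \operatorname{tr}_b\,\partial_\epsilon\mathbf t_j(\hat T_bY)=\Psi_jY .
$$
Differentiate the bilinear equation at $\epsilon=0$, apply it to $\hat T_b(\mu)$ and take $\operatorname{tr}_b$. This gives eq. 9. The same operations on the commutation relation give $[\Psi_1(u),t_1(v)]=[\Psi_1(v),t_1(u)]$, which is eq. 8 by eq. 7. $\square$

## 2.3 Plücker coordinates as expectation values

**Lemma 1.** *Let $D=\sum_{\pi\in S_m}\operatorname{sgn}(\pi)\,\Omega(\lambda_{\pi(1)},\mu_1)\cdots\Omega(\lambda_{\pi(m)},\mu_m)$. For every eigenstate,*
$$
\langle\psi|D|\psi\rangle=\det\big[\langle\psi|\Omega(\lambda_k,\mu_l)|\psi\rangle\big]_{k,l=1}^m .
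$$
*If $\psi'$ has a different eigenvalue $\hat t_{\psi'}$, then $\langle\psi|D|\psi'\rangle=\sum_k(\hat t_{\psi'}-\hat t_\psi)(\lambda_k)\,g_k$, where the $g_k$ are analytic in all variables near the origin.*

**Proof.** Decompose $\Omega$ into blocks $\Omega_{\alpha\beta}$ between the joint eigenspaces. It commutes with $SU(2)$, so the diagonal blocks are scalars by (K3). For $\alpha\ne\beta$, eq. 8 gives
$$
\Omega_{\alpha\beta}(\lambda,\mu)=(\hat t_\beta-\hat t_\alpha)(\lambda)\,A_{\alpha\beta}(\mu),
$$
with $A_{\alpha\beta}$ analytic near $0$.

Expand the product over sequences of eigenspaces $\alpha_0,\dots,\alpha_m$. For a given sequence, the $l$th factor depends on its first argument only through a scalar function $\varphi_l$. The sum over $\pi$ therefore produces $\det[\varphi_l(\lambda_k)]$.

The functions $\varphi_l$ with $\alpha_{l-1}\neq\alpha_l$ add up to $\hat t_{\alpha_m}-\hat t_{\alpha_0}$. If $\alpha_0=\alpha_m$, the determinant thus vanishes unless the sequence is constant. This is the first claim. If $\alpha_0\ne\alpha_m$, replace one such row by this sum and expand along it. $\square$

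Let $\mathbb K=\mathbb C(\lambda_1,\dots,\lambda_n)$, and let $\mathcal I_n$ be the $\mathbb K$-space of invariant operators on $n$ lines. Take disjoint sets $I,I'\subset\{1,\dots,n\}$ of equal size. Form $D$ from the variables $\lambda_I$ and $\lambda_{I'}$, and multiply it by the remaining $\hat t(\lambda_k)$.

By (K1), the lines in each term can be put in their standard order, at the cost of conjugation by $R$-matrices. The result is therefore $\mathcal T(M_{II'})$ for an element $M_{II'}\in\mathcal I_n$ which does not depend on $N$. By lemma 1,
$$
\langle M_{II'}\rangle_\psi=\det\big[\omega_\psi(\lambda_k,\lambda_l)\big]_{k\in I,\,l\in I'}. \tag{10}
$$
These minors are Plücker coordinates of the graph of the matrix $\omega_\psi$.

# 3. Thermodynamic limit of the two-point function

In this section $\mu$ is fixed, with $|\mu|<r$ and $\operatorname{Im}\mu<0$. We write $\mathcal S$ for the closed strip $|\operatorname{Im}u|\le1$.

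## 3.1 Normalized tau-functions

The function $\gamma(z)=2\,\Gamma(\frac{z+3}4)/\Gamma(\frac{z+1}4)$ satisfies $\gamma(z-1)\gamma(z+1)=z$. Put $E_j(u)=\gamma(j+1-iu)\gamma(j+1+iu)$. This is analytic and non-zero for $|\operatorname{Im}u|<j+2$, and there $|E_j(u)|=|u|(1+O(|u|^{-2}))$ at infinity. Moreover
$$
E_j^+E_j^-=E_{j-1}E_{j+1}=u^2+(j+1)^2,\qquad E_0=u\coth\frac{\pi u}4,
$$
$$
e_j(u):=\frac{E_j'(u)}{E_j(u)}=\sum_{m\ge0}\frac{(-1)^m\,2u}{u^2+(j+2m+2)^2}=\int_0^\infty e^{-(j+1)y}\,\frac{\sin uy}{\cosh y}\,dy .
$$

For an eigenstate $\psi$ define
$$
\tau_j=\frac{t_j}{E_j^N},\qquad
\dot\tau_j=\frac{\langle\psi|\Psi_j|\psi\rangle}{\hat t(\mu)E_j^N}-e_j(u-\mu)\,\tau_j,\qquad f_j=\frac{\dot\tau_j}{\tau_j}.
$$
Eqs. 2 and 9 become
$$
\tau_j^+\tau_j^-=1+Y_j,\qquad \dot\tau_j^+\tau_j^-+\tau_j^+\dot\tau_j^-=\dot Y_j, \tag{11}
$$
where $Y_j=\tau_{j-1}\tau_{j+1}$ and $\dot Y_j=\dot\tau_{j-1}\tau_{j+1}+\tau_{j-1}\dot\tau_{j+1}$. At level zero we have $Y_0=0$ and
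$$
\tau_0=\tanh^N\frac{\pi u}4,\qquad f_0(u)=\kappa(u-\mu),\qquad \kappa(u)=\frac\pi{2\sinh(\pi u/2)}.
$$
Note that $\kappa(x\pm i)=\mp2\pi i\,s(x)$, and that $|\tau_j(x\pm i)|^2=1+Y_j(x)$ for real $x$. Eq. 7 and the series for $e_1$ give
$$
\omega_\psi(\lambda,\mu)=\omega_0(\lambda-\mu)+\tfrac i2f_1(\lambda+i). \tag{12}
$$
For $j\ge1$, the function $\dot\tau_j$ is analytic in $|\operatorname{Im}u|\le2$, apart from a possible pole of $\dot\tau_1$ at $\mu-i$. This point lies outside $\mathcal S$.

**Proposition 4.** *On $\mathcal S$ we have $|\tau_j|\le j+1$. For $j\ge1$ we also have $|\dot\tau_j|\le C_\mu$, where $C_\mu$ does not depend on $j$, $N$ or $\psi$.*

**Proof.** Both functions are bounded at infinity in $\mathcal S$, so it is enough to consider its boundary.

On $\operatorname{Im}u=1$, both eigenvalues of $L(u)$ have modulus $|E_j(u)|$. Hence $T_a/E_j^N$ is unitary. On $\operatorname{Im}u=-1$ its transpose in $a$ is unitary. This proves the first bound.

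By eq. 1, $L(w)^{-1}$ and its transpose in $a$ have norm at most $C/j$ on these lines. The trace over $a$ and $b$ increases norms by at most a factor $2(j+1)$. Proposition 2 then bounds the first term of $\dot\tau_j$. The second is bounded because the integral gives $|e_j(w)|\le C/j$. $\square$

Put $h_j=\log\big((j+1)/|\tau_j|\big)$, which is non-negative on $\mathcal S$. Let $\mathcal S(a)$ be the part of $\mathcal S$ with $|\operatorname{Re}u-a|\le1$.

**Proposition 5.** *We have $\iint_{\mathcal S}h_j\le C_jN$. For any sequence of eigenstates and any real $a_N$ with $|a_N|\to\infty$, we have $\iint_{\mathcal S(a_N)}h_j=o(N)$.*

**Proof.** For any complex $\zeta$,
$$
\mathrm{p.v.}\int_{\mathbb R}\log\Big|\frac{x-\zeta}{x+i}\Big|\,dx=\pi(|\operatorname{Im}\zeta|-1)\ge-\pi .
$$
Apply this to the $N$ linear factors of $t_j(x+iy)$. The function $\log|E_j(x+iy)/(x+i)|$ is integrable over $\mathcal S$, so the first claim follows.

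The functions $N^{-1}\log|t_j(a_N+u)|-\log|a_N|$ are subharmonic on $\mathbb C$. Their upper limit is at most $0$, locally uniformly, since $|t_j(u)|\le(j+1)(|u|+j+2)^N$. By the first claim, no subsequence tends to $-\infty$. Any $L^1_{\rm loc}$ limit is subharmonic and bounded above on $\mathbb C$, so it is constant. By the first claim it is integrable over $\mathcal S$, so it is zero. $\square$

## 3.2 The holes and their displacements

We now fix a sequence of eigenstates with macrostate $\rho$, and a finite level $j$ with $1\le j\le J$. Constants may depend on the sequence, on $j$ and on $\mu$, and $N$ is taken large. Put $\Lambda(a)=Ne^{-\pi|a|/2}$.

**Lemma 2.** *On $\mathcal S$,*
$$
|\tau_{j-1}(a+iy)|\le j\,\exp\big(-c\,\Lambda(a)\cos(\pi y/2)\big). \tag{13}
$$
*The zeros of $\tau_j$ leave every compact subset of $0<|\operatorname{Im}u|<2$. Locally uniformly in this region,*
$$
N^{-1}\tau_j'(u)/\tau_j(u)\longrightarrow(\kappa*\rho_j)(u)=\int\kappa(u-x)\,d\rho_j(x). \tag{14}
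$$

**Proof.** We use induction on $j$. The function $\tau_{j-1}$ has at least $cN$ zeros in a fixed compact subset of the open strip. For $j=1$ this is explicit. For $j>1$ it follows from $\rho_{j-1}\ne0$ and the lemma at level $j-1$.

The Green function of the strip, with pole at any of these zeros, is at least $ce^{-\pi|a|/2}\cos(\pi y/2)$ at $a+iy$. The sum of these Green functions is at most $h_{j-1}$. This gives eq. 13.

Hence $Y_j\to0$ locally uniformly in the open strip, and $\tau_j^+\tau_j^-\to1$ there. This proves the statement about the zeros.

By proposition 5 and compactness, along a subsequence $N^{-1}h_j$ tends to a superharmonic function $g\ge0$ which is integrable over $\mathcal S$. Its Riesz measure is $\rho_j$. By Harnack's theorem the convergence extends, locally uniformly, to $0<|\operatorname{Im}u|<2$. Since $|\tau_j(x\pm i)|\to1$, the limit vanishes on the boundary of $\mathcal S$.

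The Riesz decomposition now gives
$$
g(u)=-\int\log\Big|\tanh\frac{\pi(u-x)}4\Big|\,d\rho_j(x)+g_0(u),
$$
where $g_0\ge0$ is harmonic and vanishes on the boundary. Such a function is a combination of $e^{\pm\pi a/2}\cos(\pi y/2)$, so integrability forces $g_0=0$. Differentiation gives eq. 14. $\square$

Eq. 14 is also true, exactly, at level zero.

The residue $r_x$ of $f_j$ at a hole $x$ is, up to sign, the displacement of that hole in the linearized problem. We need to bound it out to a distance of order $\log N$. We also need the level $j=J$, where lemma 2 says nothing about $\tau_{j+1}$.

**Lemma 3.** *There is a constant $A$ such that every zero $x\in\mathcal S$ of $\tau_j$ with $\Lambda=\Lambda(\operatorname{Re}x)\ge A$ is simple, and satisfies $|\operatorname{Im}x|\le C/\Lambda$ and $|r_x|\le C/\Lambda$. If $v=x\pm i$ is chosen in $\mathcal S$, then*
$$
r_x=\frac{f_{j-1}(v)+f_{j+1}(v)}{(\log Y_j)'(v)}. \tag{15}
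$$
*Moreover $0\le\vartheta_j\le1$.*

**Proof.** We treat $\operatorname{Im}x\le0$, so that $v=x+i$. The other case is symmetric. Put $a=\operatorname{Re}x$.

By eq. 11, $Y_j(v)=-1$. Proposition 4 then gives $|\tau_k(v)|\ge1/(j+2)$ for both $k=j-1$ and $k=j+1$. By eq. 13, $|\operatorname{Im}x|\le C/\Lambda$. So $v$ is as close to $a+i$ as we wish when $A$ is large.

**A disc without zeros.** The function $Y_k$ is bounded on $\mathcal S$, hence Lipschitz near $\mathbb R$. For real $y$ this gives
$$
|\tau_k(y+i)|^2\le1+Y_k(a)+C|y-a|.
$$
The bounded subharmonic function $|\tau_k|^2$ lies below its Poisson integral. The harmonic measure at $v$ concentrates at $a+i$ as $A\to\infty$. Hence $1+Y_k(a)\ge c$ for large $A$.

There is therefore a disc $\Delta$ about $a+i$, whose radius $\delta$ depends only on $j$, on which $|1+Y_k(u-i)|\ge c/2$. By eq. 11, $\tau_k$ has no zero in $\Delta$.

**A lower bound on the derivative.** The function
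$$
\phi(u)=\tfrac12\log|1+Y_k(u-i)|-\log|\tau_k(u)|
$$
is harmonic in $\Delta$. It vanishes on the horizontal diameter and is at least $-C$ on the lower half disc. Add to it $C$ times the harmonic measure of the lower semicircle. The sum is non-negative in the half disc and vanishes on the diameter.

By the Poisson formula for the half disc, the downward derivative of this sum near the centre is at least $c$ times its value at $u_0=a+i-i\delta/2$. Consequently, with $\partial_y$ the derivative in $\operatorname{Im}u$,
$$
\partial_y\log|\tau_k|(v)\ge c\,\phi(u_0)-C .
$$
For $k=j+1$ the right side is bounded below. For $k=j-1$ it is at least $c\Lambda-C$, by eq. 13. Adding the two, we find $|Y_j'(v)|\ge c\Lambda$ for large $A$.

**The residue.** At $u=v$, the derivative of the first equation in eq. 11, and the second equation itself, read
$$
\tau_j(x+2i)\,\tau_j'(x)=Y_j'(v),\qquad \tau_j(x+2i)\,\dot\tau_j(x)=\dot Y_j(v).
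$$
So the zero is simple and $r_x=\dot Y_j(v)/Y_j'(v)$. This is eq. 15. The bound on $r_x$ follows because $\dot Y_j(v)$ is bounded.

**The spacing of the holes.** Let $j<J$ and $\varrho=s*(\rho_{j-1}+\rho_{j+1})$, which is positive on $\mathbb R$. Lemma 2 applies at the levels $j\pm1$. It gives
$$
N^{-1}(\log Y_j)'(u+i)\to-2\pi i\,\varrho(u),
$$
locally uniformly near the real axis. At any two holes, the values of $\log Y_j(u+i)$ differ by a multiple of $2\pi i$. So distinct holes within $\varepsilon$ of a point $a$ have real parts at least $1/\big(N(\varrho(a)+O(\varepsilon))\big)$ apart. Therefore $\rho_j\le\varrho(x)\,dx$. $\square$

## 3.3 Derivation of the integral equations

**Lemma 4.** *For a sequence of eigenstates with macrostate $\rho$, we have $\omega_\psi\to\omega_\rho$ uniformly on a neighbourhood of $(0,0)$ in $\mathbb C^2$.*

**Proof.** Let $1\le j\le J$. Inside the strip $\tau_j$ may be exponentially small, so we must first show that $f_j$ stays bounded.

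**Step 1: removing the poles.** Enlarge $A$ so that $|Y_j(a)|\le\frac12$ whenever $\Lambda(a)\ge A$, and define $b_N>0$ by $\Lambda(b_N)=A$. Put
$$
\Sigma(u)=\sum_xr_x\,\kappa(u-x),
$$
where the sum is over the holes with $|\operatorname{Re}x|\le b_N$. There are at most $N$ of them, and $|r_x|\le CN^{-1}e^{\pi|\operatorname{Re}x|/2}$ by lemma 3. Since $\kappa$ decays like $e^{-\pi|\operatorname{Re}u|/2}$,
$$
|\Sigma(a\pm i)|+\iint_{\mathcal S(a)}|\Sigma|\le Ce^{\pi|a|/2}. \tag{16}
$$
For the same reason, $\Sigma$ is uniformly bounded on each compact subset of $\mathcal S\setminus\mathbb R$.

The function $G=(f_j-\Sigma)/\cosh^2(\pi u/4)$ is analytic in the rectangle $|\operatorname{Re}u|\le b_N$, $|\operatorname{Im}u|\le1$. It is bounded by $C$ on the horizontal sides, where $|\tau_j|^2\ge\frac12$. Everywhere in the rectangle,
$$
\log^+|G|\le C+h_j+\log(1+|\Sigma|).
$$
By proposition 5, eq. 16 and Jensen's inequality, the right side has integral $o(N)$ over $\mathcal S(\pm b_N)$. We can thus choose $b\in[b_N-1,b_N]$ such that $\log^+|G|$ has integral $o(N)$ over the segments $\operatorname{Re}u=\pm b$.

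Seen from a fixed compact set, the harmonic measure of these segments has density $O(e^{-\pi b/2})=O(1/N)$. Since $\log^+|G|$ is subharmonic, $\limsup|G|\le C$ locally uniformly on $\mathcal S$. Hence
$$
\limsup_{N\to\infty}|f_j-\Sigma|\le Ce^{\pi|\operatorname{Re}u|/2}\quad\text{locally uniformly on }\mathcal S. \tag{17}
$$
In particular $f_j$ is locally uniformly bounded on $\mathcal S\setminus\mathbb R$.

**Step 2: passing to a limit.** For $j>1$, step 1 and eq. 13 show that $\dot\tau_{j-1}=f_{j-1}\tau_{j-1}$ tends to zero off the real axis in the open strip. It is bounded, so it tends to zero locally uniformly in the whole open strip. For $j=1$ the same holds away from $u=\mu$, by the explicit formula.

By eq. 11 we therefore have, locally uniformly near $\mathbb R$,
$$
f_j^++f_j^-=\dot Y_j/(1+Y_j)\to0 .
$$
Thus $f_j$ is also locally bounded slightly beyond the boundary of $\mathcal S$.

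Pass to a subsequence along which each $f_j$ with $j\le J$ converges, locally uniformly in a neighbourhood of $\mathcal S\setminus\mathbb R$. Call the limit $f_j^\infty$. It satisfies $f_j^\infty(x+i)=-f_j^\infty(x-i)$. Put
$$
p_j(x)=\frac i{2\pi}f_j^\infty(x+i).
$$
Then $p_0(x)=s(x-\mu)$. Since $|\tau_j(x+i)|\to1$, proposition 4 bounds the $p_j$ uniformly in $j$.

**Step 3: the density of the residues.** The measures $\sum_xr_x\delta_x$ converge vaguely to $d_j(x)\,dx$, where
$$
d_j=\vartheta_j\,(p_{j-1}+p_{j+1})\quad(j<J),\qquad d_J=0 .
$$
For $j<J$ this follows from eqs. 14 and 15. They show that $Nr_x$ differs by $o(1)$ from the continuous function $(p_{j-1}+p_{j+1})/\varrho$, uniformly on compact sets. For $j=J$, a compact set contains $o(N)$ holes, each with residue $O(1/N)$.

**Step 4: identifying the limit.** Consider $B=f_j^\infty-\kappa*d_j$. If we subtract from $f_j$ the polar terms near a given real interval, with a continuous cutoff, what remains is analytic and uniformly bounded near that interval. So step 3 shows that $B$ is analytic across $\mathbb R$.

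The relation $B(u+2i)=-B(u)$ extends $B$ to an entire function. By eqs. 16 and 17, the boundedness of $d_j$ and the mean value property, $|B(u)|\le Ce^{\pi|\operatorname{Re}u|/2}$. Its Fourier expansion therefore contains only $e^{\pi u/2}$ and $e^{-\pi u/2}$. As $B$ is bounded on $\operatorname{Im}u=1$, it vanishes.

Hence $p_j=s*d_j$. If we set $p_j=0$ for $j>J$, we obtain the bounded solution of eq. 4. By proposition 1, the limit does not depend on the subsequence.

Eq. 12 now gives $\omega_\psi\to\omega_\rho$ for small real $\lambda$ and small $\mu$ with $\operatorname{Im}\mu<0$. These points form a set of uniqueness for analytic functions. Proposition 2 and Vitali's theorem complete the proof. $\square$

# 4. Completeness of the determinant expressions

## 4.1 Null elements

Write $R_{kl}=R_{kl}(\lambda_k-\lambda_l)$, and put
$$
A_k=R_{1k}\cdots R_{k-1,k},\qquad B_k=R_{kn}\cdots R_{k,k+1}.
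$$
By (K1), conjugation by $A_k$ moves $\hat T_k$ to the far left of $\hat T_1\cdots\hat T_n$, and conjugation by $B_k$ moves it to the far right.

Let $X$ be a constant invariant operator which acts trivially on line $k$. We call
$$
\nu_k(X)=A_k^{-1}XA_k-B_k^{-1}XB_k
$$
a *null element*. It satisfies
$$
\mathcal T(\nu_k(X))=[\hat t(\lambda_k),\mathcal T(X)], \tag{18}
$$
where line $k$ is omitted on the right. Its expectation thus vanishes in every eigenstate.

**Example, $n=3$.** Put $\lambda_{kl}=\lambda_k-\lambda_l$, $W(\lambda,\mu)=((\lambda-\mu)^2+4)\,\omega_\psi(\lambda,\mu)$ and $W_{kl}=W(\lambda_k,\lambda_l)$. We have $\langle P_{12}\rangle=W_{12}$ and $\langle P_{23}\rangle=W_{23}$. Both terms of $\nu_2(P_{13})$ have expectation $W_{13}$. Solving these two equations gives
$$
\langle P_{13}\rangle=W_{13}+\frac4{\lambda_{13}}\Big(\frac{W_{13}-W_{23}}{\lambda_{12}}+\frac{W_{13}-W_{12}}{\lambda_{23}}\Big)\ \xrightarrow{\ \vec\lambda\to0\ }\ \big(W+2\partial_\lambda^2W-4\partial_\lambda\partial_\mu W\big)(0,0).
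$$
With $\omega_0$ in place of $\omega_\psi$ this is $1-8\log2+\frac92\zeta(3)$, which is Takahashi's ground state value.

For general $n$ we count dimensions. Let
$$
m_n=\sum_m\binom n{2m}\frac1{m+1}\binom{2m}m .
$$
This is the number of paths of length $n$ from $0$ to $0$ in $\mathbb Z_{\ge0}$ with steps $0,\pm1$.

**Proposition 6.** *The span of the null elements has codimension at most $m_n$ in $\mathcal I_n$.*

**Proof.** Put $\lambda_k=\xi^k$ and let $\xi\to\infty$. Up to scalar factors,
$$
A_k=1-2i\xi^{-k}\sum_{l<k}P_{lk}+O(\xi^{-k-1}),\qquad B_k=1+O(\xi^{-k-1}).
$$
Hence $\xi^k\nu_k(X)\to i\,\partial_kX$, where
$$
\partial_kX=\sum_\alpha\Big[\sum_{l<k}\sigma_l^\alpha,X\Big]\sigma_k^\alpha .
$$

We build a basis of the invariant operators by coupling the factors $\operatorname{End}\mathbb C^2$ one at a time. If $F$ is irreducible of integer spin $\ell$, then $F\otimes\operatorname{End}\mathbb C^2$ is the sum of the following modules:

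- one of spin $\ell+1$;
- a copy of $F$ embedded by $v\mapsto v\otimes1$;
- if $\ell\ge1$, one of spin $\ell-1$;
- if $\ell\geq1$, a second copy of $F$ embedded by $v\mapsto\sum_\alpha S^\alpha v\otimes\sigma^\alpha$.

The basis is thus indexed by paths from $0$ to $0$ with two kinds of flat step.

Suppose a basis vector has a flat step of the second kind at position $k$. It is then a non-zero multiple of $\partial_kX$, where $X$ has a flat step of the first kind there. So all but $m_n$ of the basis vectors are limits of rescaled null elements. These null elements are linearly independent for large $\xi$, and hence over $\mathbb K$. $\square$

## 4.2 Independence of the minors

**Proposition 7.** *Among the $M_{II'}$ there are $m_n$ which are linearly independent modulo the null elements.*

**Proof.** For each path counted by $m_n$, let $I=\{k_1<\dots<k_m\}$ be its up steps and $I'=\{l_1<\dots<l_m\}$ its down steps. Then $k_a<l_a$ for every $a$.

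**Independence as polynomials.** Take indeterminates $x_{kl}=x_{lk}$ and give $x_{kl}$ the weight $kl$. By the rearrangement inequality, the unique heaviest monomial of $\det[x_{kl}]_{I\times I'}$ is $\prod_ax_{k_al_a}$. This monomial determines the path. So these $m_n$ minors are linearly independent.

**The ground state.** At $\mu=0$, eq. 4 is solved by $p_j=s*\rho_j$ for $j\le J$, and $p_j=0$ beyond. By eq. 6 and lemma 4,
$$
\langle\psi|P_{12}|\psi\rangle=4\omega_\psi(0,0)\longrightarrow1-2\log2+4\pi\int s\,d\rho_1 .
$$
By (K4), a sequence of ground states therefore has $\rho_1=0$. Along it, $\omega_\psi(\lambda,\mu)\to\omega_0(\lambda-\mu)$.

**Independence of the values.** Suppose that a combination of the chosen $M_{II'}$ lies in the span of the null elements. Clear denominators, apply eq. 10 and pass to the limit along ground states. We obtain a polynomial $\mathcal P(\vec\lambda,x)$ which vanishes under the substitution $x_{kl}=\omega_0(\lambda_k-\lambda_l)$. In each of its monomials, no index occurs in two of the factors $x_{kl}$.

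We show by induction on $n$ that such a polynomial is zero. The coefficient of $x_{kl}$ involves no $x$ with index $k$ or $l$. After the substitution it is therefore a polynomial in $\lambda_k$ and $\lambda_l$.

By eq. 5, $\omega_0$ has a pole at $2im$ for every $m\ge1$. So this coefficient vanishes on all the hyperplanes $\lambda_k-\lambda_l=2im$, and hence identically. By induction it is zero before the substitution. Thus $\mathcal P$ contains no $x_{kl}$, and so $\mathcal P=0$. The first paragraph shows that the combination was trivial. $\square$

## 4.3 Proof of theorems 1 and 2

By propositions 6 and 7 we can write
$$
O=\sum c_{II'}\,M_{II'}+\sum c_{k,X}\,\nu_k(X), \tag{19}
$$
with coefficients in $\mathbb K$ that do not depend on $N$. Restrict to a line $\vec\lambda=\epsilon\vec a$ on which no denominator vanishes identically. By eqs. 10 and 18,
$$
\langle O\rangle_\psi=\sum c_{II'}(\epsilon\vec a)\,\det\big[\omega_\psi(\epsilon a_k,\epsilon a_l)\big]_{k\in I,\,l\in I'} .
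$$
The left side is analytic at $\epsilon=0$, where it equals $\langle\psi|O|\psi\rangle$ by eq. 6. The coefficient of $\epsilon^0$ on the right is a fixed polynomial in finitely many Taylor coefficients of $\omega_\psi$. This defines $F_O$ and proves the first part of theorem 1.

Let $K\ge n$ bound the orders of the poles at $\epsilon=0$ of the coefficients in eq. 19, as $O$ runs over a basis. If $\psi$ and $\psi'$ share the eigenvalues of $U,Q_1,\dots,Q_K$, then $\hat t_\psi-\hat t_{\psi'}=O(\lambda^{K+1})$.

Suppose also that they lie in different eigenspaces. By eq. 18 and the second part of lemma 1, the matrix elements of every $\mathcal T(\nu_k(X))$ and every $\mathcal T(M_{II'})$ are $O(\epsilon^{K+1})$. So $\langle\psi|\mathcal T(O)|\psi'\rangle$ vanishes at $\epsilon=0$, and eq. 6 gives $\langle\psi|O|\psi'\rangle=0$. This completes theorem 1.

By lemma 4, every Taylor coefficient of $\omega_\psi$ converges to that of $\omega_\rho$. Theorem 2 follows. $\square$

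# 5. Relaxation from a product state

We now prove theorem 3. Choose the eigenspace $\alpha$ at random, with probability $\|\Pi_\alpha\Phi\|^2$, and write $\mathbb E$ for the expectation. By (K3), $\Pi_\alpha O\Pi_\alpha$ is a multiple of $\Pi_\alpha$. The sum in the theorem is therefore $\mathbb E\langle\psi|O|\psi\rangle$.

**A finite matrix.** Let $T^{(q)}$ be the monodromy matrix of $q$ sites. On two auxiliary spaces of spin $j/2$ define
$$
\mathsf M_j(y,x)=\frac{\langle\chi|T_a^{(q)}(y+i)\,T_{a'}^{(q)}(x-i)|\chi\rangle}{\big(E_j(y+i)E_j(x-i)\big)^q}.
$$
Since $\Phi$ is a product state,
$$
\mathbb E\big[\tau_j(y+i)\tau_j(x-i)\big]=\operatorname{tr}\mathsf M_j(y,x)^{N/q}.
$$

**Concentration of the holes.** We show by induction that $\rho_j^\psi$ converges in probability to a deterministic measure $\rho_j$, up to and including the first level at which this measure is zero.

Suppose that this holds below level $j$, with non-zero limits. Take any subsequence along which the joint laws of the hole measures converge. By Skorokhod's theorem we may realize the convergence almost surely. The limit has $J\ge j$, so lemma 2 applies. For real $x$ and $\eta$, bounded convergence gives
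$$
\operatorname{tr}\mathsf M_j(x+\eta/N,x)^{N/q}\longrightarrow\mathbb E\exp\big(-2\pi i\eta\,(s*\rho_j)(x)\big).
$$

At $\eta=0$ the limit is $1$ for every such subsequence. Hence $\operatorname{tr}\mathsf M_j(x,x)^m\to1$ as $m\to\infty$. This forces $\mathsf M_j(x,x)$ to have a simple eigenvalue $1$, with all its other eigenvalues inside the unit circle.

Let $\zeta_j(y,x)$ be the analytic continuation in $y$ of this eigenvalue. The traces then converge to $\exp(\eta\,\partial_y\zeta_j/q)$, with the derivative taken at $y=x$. A characteristic function of this form belongs to a constant, so almost surely
$$
(s*\rho_j)(x)=\frac i{2\pi q}\,\partial_y\zeta_j(y,x)\Big|_{y=x}. \tag{20}
$$
The function $s*\rho_j$ is continuous, and the Fourier transform of $s$ has no zero. So eq. 20 at rational $x$ determines $\rho_j$, which completes the induction.

The function $\omega_\rho$ involves only the levels $j\le J$. Theorem 2 and bounded convergence now give $\mathbb E\langle\psi|O|\psi\rangle\to F_O(\omega_\rho)$.

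**The time average.** For each $N>K$, exclude the finitely many hyperplanes on which $H$ takes equal values at two different joint eigenvalues of $Q_1,\dots,Q_K$. For the remaining $c$, the infinite time average is the sum of $\langle\Phi|\Pi_\alpha\bar O\,\Pi_\beta|\Phi\rangle$ over the pairs $\alpha,\beta$ which share these $K$ charges.

The operator $\bar O$ commutes with $U$, so only pairs with the same eigenvalue of $U$ contribute. By theorem 1, the terms with $\alpha\ne\beta$ then vanish. What remains is $\mathbb E\langle\psi|O|\psi\rangle$. $\square$
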